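\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\La}{\Lambda}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title[Sums of powers and Lehmer's conjecture]
{On sums of powers in a finite field\\ and Lehmer's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R06; Secondary 11H31, 11T30, 05C25}
\keywords{Lehmer's conjecture, Mahler measure, diameter, affine group, stable lattice.}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $a\in\BF_p^*$ have order $t$, with $\varphi(t)\ge\log p$. Join each $x\in\BF_p$ to $x+1$ and to $ax$. We prove that these graphs have diameter $O(\log p)$, uniformly in $p$ and $a$, if and only if Lehmer's conjecture holds. No primes or multipliers have to be excluded. Unconditionally, the diameter is $O(t)$, and it is also $O\bigl(\log p\,(\log\log p/\log\log\log p)^3\bigr)$.
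\end{abstract}

\maketitle

\section{Introduction and auxiliary results}

Let $R\ne0$ be a finite commutative ring and $a$ a unit of $R$ such that $R=\BZ[a]$. The main case is $R=\BF_p$. Let $D(R,a)$ be the diameter of the undirected graph on $R$ with the edges
\[
x\sim x+1,\qquad x\sim ax.
\]
The degrees are at most $4$, so $D(R,a)\gg\log|R|$. On the other hand, by Horner's rule, the distance from $0$ to $\sum_{j<n}c_ja^j$, where $c_j\in\BZ$, is at most $n+\sum|c_j|$. For instance, $D(\BF_p,2)\asymp\log p$. Is it true that $D(\BF_p,a)\le C\log p$ with an absolute constant $C$, provided that the multiplicative order of $a$ is not too small?

This question goes back to Bukh, Harper, Helfgott and Lindenstrauss; see \cite{He,BV}. An estimate of Konyagin \cite{Ko} for exponential sums gives $D(\BF_p,a)\le(\log p)^{2+o(1)}$ when the order of $a$ is, say, at least $(\log p)^2$. For most $p$ and $a$, Breuillard and Varj\'u \cite{BV2} obtained logarithmic mixing of the associated random walk under the Generalized Riemann Hypothesis.

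The multipliers which may cause trouble come from algebraic numbers of small Mahler measure. Recall that the measure of $f(x)=b\prod(x-\alpha_i)$ is $M(f)=|b|\prod\max\{1,|\alpha_i|\}$. Put
\[
M_0=\inf\{M(f)\mid f\in\BZ[x],\ M(f)>1\}.
\]
Lehmer's conjecture states that $M_0>1$. Breuillard and Varj\'u \cite{BV} showed that it is equivalent to a growth property of sums of powers modulo \emph{almost every} prime. In particular, a positive answer to the question would imply Lehmer's conjecture.

Our aim is to prove the converse: Lehmer's conjecture implies the logarithmic bound for \emph{every} prime. Thus the two problems are equivalent (Theorem~\ref{thm:equiv}). We do not prove Lehmer's conjecture, so the logarithmic bound remains conditional in general. What we obtain without it is in Theorem~\ref{thm:field} and Corollaries~\ref{cor:dob} and~\ref{cor:cayley}.

Konyagin's idea was that a geometric progression modulo $1$ which stays close to $0$ satisfies a linear recurrence of small Mahler measure. We prove a version of this for a whole lattice of such progressions, and combine it with a sharp bound for covering radii.

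\medskip
We need some facts about lattices. A \emph{sublattice} of a lattice $\La$ is a subgroup $N$ of any rank, and $\det N$ is its covolume in its span, with $\det\{0\}=1$. It is \emph{primitive} if $N=\La\cap\spn N$. Only finitely many sublattices have determinant below a given bound. We write $\La^*$ for the dual lattice and $\mu(\La)$ for the Euclidean covering radius. A lattice is \emph{stable} if its determinant is $1$ and all its sublattices have determinant at least $1$. The dual of a stable lattice is stable.

\begin{thm}[\cite{RS,KL}]\label{thm:RS}
There is an absolute constant $C_0$ such that $\mu(\La)\le C_0\sqrt n$ for every stable lattice $\La$ of rank $n$.
\end{thm}

Regev and Stephens-Davidowitz \cite[Section~6]{RS} deduced this from Bourgain's slicing conjecture, which has since been proved by Klartag and Lehec \cite{KL}. We use it in the following standard form.

\begin{lemma}\label{lem:cover}
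If $\La$ has rank $n$ and every sublattice of $\La^*$ has determinant at least $1$, then $\mu(\La)\le C_0\sqrt n$.
\end{lemma}
\begin{proof}
We use induction on $n$. After dilating $\La$, which only increases $\mu(\La)$, we may assume that some sublattice $N\subset\La^*$ of rank $k\ge1$ has determinant exactly $1$. Then $N$ is primitive and stable. Put $W=\spn N$. The orthogonal projection of $\La$ to $W$ is $N^*$, and $\mu(N^*)\le C_0\sqrt k$ by Theorem~\ref{thm:RS}. If $k=n$, we are done.

Otherwise, the dual of $\La\cap W^\perp$ is the projection of $\La^*$ to $W^\perp$. A sublattice of this projection has the same determinant as its preimage in $\La^*$, because $\det N=1$. So the induction hypothesis applies to $\La\cap W^\perp$. Approximating a given point first in the direction of $W$ and then in that of $W^\perp$, we get
\[
\mu(\La)^2\le\mu(N^*)^2+\mu(\La\cap W^\perp)^2\le C_0^2k+C_0^2(n-k).\qedhere
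\]
\end{proof}

Fix $B>0$ and define the \emph{weight} of a sublattice by
\[
w(N)=B^{\rk N}\det N.
\]
We call $N\subset\La$ \emph{extremal} if it has the least weight and, subject to this, the largest rank. An extremal sublattice exists, and it is primitive. It is a term of the canonical filtration of Stuhler \cite{St} and Grayson \cite{Gr}, and the next lemma is the usual functoriality of that filtration.

\begin{lemma}\label{lem:funct}
Let $N\subset\La$ and $N'\subset\La'$ be extremal. If $\pi$ is a linear map of norm at most $1$ with $\pi\La\subset\La'$, then $\pi N\subset N'$.
\end{lemma}
\begin{proof}
Put $N''=N\cap\pi^{-1}N'$. Since $N'$ is primitive, so is $N''$. Regard $N/N''$ and $(N'+\pi N)/N'$ as lattices with the quotient Euclidean norms. The map $\pi$ induces an isomorphism from the first onto the second, and this isomorphism has norm at most $1$. Hence
\[
\frac{w(N'+\pi N)}{w(N')}\le\frac{w(N)}{w(N'')}\le1.
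\]
So $N'+\pi N$ also has the least weight. By the choice of $N'$, it has the same rank as $N'$, and therefore equals $N'$.
\end{proof}

The Mahler measure enters through the following well-known estimate.

\begin{lemma}\label{lem:height}
Let $f=\sum_{i=0}^kf_ix^i\in\BZ[x]$ be primitive of degree $k<m$, and put
\[
W_m(f)=\Bigl\{y\in\BR^m\Bigm|\sum_{i=0}^kf_iy_{i+j}=0\ \text{ for }0\le j<m-k\Bigr\}.
\]
Then $\dim W_m(f)=k$ and $\det(W_m(f)\cap\BZ^m)\ge M(f)^{m-k}$.
\end{lemma}
\begin{proof}
Identify $\BR^m$ with the polynomials of degree less than $m$. Let $F$ be the lattice with basis $x^jf$, $0\le j<m-k$, so that $W_m(f)=F^\perp$. By Gauss's lemma, $F$ is primitive in $\BZ^m$, whence $\det(F^\perp\cap\BZ^m)=\det F$; see \cite{Sch}. Each Gram--Schmidt vector of our basis has the form $gf$ with a monic real polynomial $g$. By Landau's inequality, $\|gf\|_2\ge M(gf)\ge M(f)$, and $\det F$ is the product of these $m-k$ norms.
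\end{proof}

For lower bounds we count sums of powers by looking at all their conjugates, as in \cite{Ga,BV}. Put
\[
S_n(a)=\Bigl\{\sum_{j=0}^{n-1}\varepsilon_ja^j\Bigm|\varepsilon_j\in\{0,1\}\Bigr\}.
\]

\begin{lemma}\label{lem:count}
Let $g$ be the minimal polynomial of an algebraic unit $\alpha$ of degree $d$. There is a constant $C_g$ with the following property. If $a\in\BF_p$ is a root of $g$ and $n\ge1$, then
\begin{enumerate}
\item $|S_n(a)|\le C_g\,n^dM(g)^n$;
\item at most $C_g\,n^dM(g)^{2n}$ vertices lie within distance $n$ of $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is a ring homomorphism $\BZ[\alpha]\to\BF_p$ with $\alpha\mapsto a$. Let $\alpha_1,\dots,\alpha_d$ be the conjugates of $\alpha$. Since $\BZ[\alpha]$ is a lattice in the Minkowski embedding, the number of its elements whose $i$th conjugate has modulus at most $\rho_i$ for all $i$ is at most $C_g\prod\rho_i$, whenever all $\rho_i\ge1$.

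For (1), take $\rho_i=n\max\{1,|\alpha_i|\}^n$. For (2), note that each vertex in question is the image of some $\sum_{|j|\le n}c_j\alpha^j$ with $\sum|c_j|\le n$. Take $\rho_i=n\max\{|\alpha_i|,|\alpha_i|^{-1}\}^n$ and use $\prod|\alpha_i|=1$.
\end{proof}

\section{Main results}

We begin with arbitrary finite rings. The first theorem says that short representations can fail to exist only if a polynomial of small degree and small measure vanishes at $a$ in a large quotient of $R$.

\begin{thm}\label{thm:ring}
Let $B\ge2$ and let $n\ge6\log_2|R|$ be an integer. Suppose that
\begin{equation}\label{eq:hyp}
|R/f(a)R|\le B^{\deg f}M(f)^{n/2}
\end{equation}
for every non-constant primitive $f\in\BZ[x]$. Then every element of $R$ can be written as
\begin{equation}\label{eq:rep}
\sum_{j=0}^{n-1}c_ja^j,\qquad c_j\in\BZ,\qquad\sum_{j=0}^{n-1}c_j^2\le C_0^2B^2n.
\end{equation}
In particular, $D(R,a)\le2(1+C_0B)n$.
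\end{thm}
\begin{proof}
Put $L=\log_2|R|$ and $r=\lfloor L\rfloor\ge1$. The additive groups generated by $1,a,\dots,a^{j-1}$ increase strictly with $j$ until they reach $R$, so their orders at least double at each step. Since $a$ is a unit, it follows that
\begin{equation}\label{eq:gen}
\text{any $r$ consecutive powers of $a$ generate $R$ additively.}
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{The lattices.}
For $m\ge r$ put
\[
\La_m=\Bigl\{c\in\BZ^m\Bigm|\sum_{j=0}^{m-1}c_ja^j=0\Bigr\}.
\]
Then $\BZ^m/\La_m\cong R$. The dual $\La_m^*$ consists of all $y\in\BR^m$ for which there is a homomorphism $\chi_y\colon R\to\BR/\BZ$ with
\[
y_j\equiv\chi_y(a^j)\pmod1,\qquad0\le j<m.
\]
The map $y\mapsto\chi_y$ is a homomorphism with kernel $\BZ^m$. Thus $\BZ^m$ has index $|R|$ in $\La_m^*$. Sublattices of $\BZ^m$ have determinant at least $1$, so
\begin{equation}\label{eq:triv}
\det N\ge|R|^{-1}\quad\text{for every sublattice }N\subset\La_m^*.
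\end{equation}

Let $N_m$ be an extremal sublattice of $\La_m^*$, of rank $k_m$ and weight $B^{-u_m}$. Since $w(\{0\})=1$, we have $u_m\ge0$. By \eqref{eq:triv} and $B\ge2$,
\begin{equation}\label{eq:ku}
k_m+u_m\le L.
\end{equation}

Suppose that $u_n=0$. Then every sublattice of $B\La_n^*$ has determinant at least $1$, and Lemma~\ref{lem:cover} gives $\mu(\La_n)\le C_0B\sqrt n$. So every coset of $\La_n$ in $\BZ^n$ contains a vector of at most this length, which is \eqref{eq:rep}. Such a vector has $\sum|c_j|\le C_0Bn$, and the bound for the diameter follows.

From now on we assume that $u_n>0$, and we find a polynomial which violates \eqref{eq:hyp}.

\smallskip\noindent\textbf{Step 2.} \emph{Shortening the vectors.}
Let $m\ge r+1$. Let $\pi_0,\pi_1\colon\BR^m\to\BR^{m-1}$ delete the last and the first coordinate, respectively. Both map $\La_m^*$ into $\La_{m-1}^*$; for $\pi_1$, use the character $x\mapsto\chi_y(ax)$. By Lemma~\ref{lem:funct},
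\begin{equation}\label{eq:incl}
\pi_0N_m\subset N_{m-1},\qquad\pi_1N_m\subset N_{m-1}.
\end{equation}
If $y\in\La_m^*$ and $\pi_iy=0$, then $\chi_y=0$ by \eqref{eq:gen}. So the kernel of $\pi_i$ in $\La_m^*$ is $\BZ e$, where $e$ is the deleted unit coordinate vector. For each $i$ there are two possibilities.

If $e\notin\spn N_m$, then $\pi_i$ is injective on $\spn N_m$. It preserves the rank of $N_m$ and does not increase its determinant. Together with \eqref{eq:incl}, this gives
\begin{equation}\label{eq:inj}
k_{m-1}\ge k_m,\qquad u_{m-1}\ge u_m.
\end{equation}

If $e\in\spn N_m$, then $e\in N_m$, because $N_m$ is primitive. In this case $\pi_iN_m$ has rank $k_m-1$ and determinant $\det N_m/\|e\|_2=\det N_m$. Hence
\begin{equation}\label{eq:noninj}
k_{m-1}\ge k_m-1,\qquad u_{m-1}\ge u_m+1.
\end{equation}

Call $m$ \emph{good} if both $\pi_0$ and $\pi_1$ are injective on $\spn N_m$ and $k_{m-1}=k_m$. If $m$ is not good, then \eqref{eq:inj} and \eqref{eq:noninj} show that
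\[
k_{m-1}+2u_{m-1}\ge k_m+2u_m+1.
\]
By \eqref{eq:ku}, the quantity $k_m+2u_m$ always lies in $[0,2L]$. Since $n-2L\ge4L\ge r+1$, there is a good $m$ with $n-2L\le m\le n$. Fix it, and write $N=N_m$, $k=k_m$ and $W=\spn N$. We have $u_m\ge u_n>0$, so $w(N)<1$ and $k\ge1$. Moreover,
\begin{equation}\label{eq:mk}
m-k\ge n-3L\ge n/2\ge r.
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The recurrence.}
By \eqref{eq:incl}, both $\pi_0$ and $\pi_1$ map $W$ isomorphically onto $\spn N_{m-1}$. So $T=(\pi_0|_W)^{-1}\circ\pi_1$ is a linear automorphism of $W$. It is defined over $\BQ$, because $\La_m^*\subset\BQ^m$. We have $(Ty)_j=y_{j+1}$ for $0\le j\le m-2$, and by induction
\[
(T^iy)_j=y_{i+j}\qquad(y\in W,\ i+j\le m-1).
\]
Let $f\in\BZ[x]$ be a primitive polynomial proportional to the characteristic polynomial of $T$. It has degree $k$. The Cayley--Hamilton theorem gives $W\subset W_m(f)$, and comparing dimensions we get $W=W_m(f)$. Since $N$ is primitive in $\La_m^*\supset\BZ^m$, we have $N\cap\BZ^m=W\cap\BZ^m$. By Lemma~\ref{lem:height} and \eqref{eq:mk},
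\[
\det(N\cap\BZ^m)\ge M(f)^{n/2}.
\]

Now let $y\in N$. Reducing the equations of $W_m(f)$ modulo $1$, we obtain $\chi_y(a^jf(a))=0$ for $0\le j<m-k$. By \eqref{eq:gen} and \eqref{eq:mk}, the character $\chi_y$ vanishes on $f(a)R$. Therefore $[N:N\cap\BZ^m]\le|R/f(a)R|$, and
\[
1>w(N)=\frac{B^k\det(N\cap\BZ^m)}{[N:N\cap\BZ^m]}\ge\frac{B^kM(f)^{n/2}}{|R/f(a)R|}.
\]
This contradicts \eqref{eq:hyp}.
\end{proof}

For the rest of this section $R=\BF_q$ is a field, $t$ is the multiplicative order of $a$, and $\varphi$ is Euler's function. Let $\ell(a)$ be the least value of $\log M(g)$ over the irreducible non-cyclotomic $g\in\BZ[x]$ with $g(a)=0$ and $1\le\deg g\le\log_2q$. If there is no such $g$, put $\ell(a)=\infty$. Since $a\ne0$, Kronecker's theorem shows that $\ell(a)>0$, and hence $\ell(a)\ge\log M_0$.

\begin{thm}\label{thm:field}
Put $B=2q^{1/\varphi(t)}$, and let $n$ be an integer such that
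\[
n\ge6\log_2q\qquad\text{and}\qquad n\ge2\min\Bigl\{t,\frac{\log q}{\ell(a)}\Bigr\}.
\]
Then every element of $\BF_q$ has a representation \eqref{eq:rep}. Consequently, with an absolute constant $C_1$,
\[
D(\BF_q,a)\le C_1\,q^{1/\varphi(t)}\Bigl(\log q+\min\Bigl\{t,\frac{\log q}{\ell(a)}\Bigr\}\Bigr).
\]
\end{thm}
\begin{proof}
We check \eqref{eq:hyp}. If $f(a)\ne0$, its left-hand side is $1$. Otherwise $f$ has a non-constant irreducible factor $g\in\BZ[x]$ with $g(a)=0$, and it is enough to show that
\begin{equation}\label{eq:g}
q\le B^{\deg g}M(g)^{n/2}.
\end{equation}

\smallskip\noindent\textbf{Case 1.} $\pm g$ is the $s$th cyclotomic polynomial. Then $a^s=1$, so $t$ divides $s$ and $\deg g=\varphi(s)\ge\varphi(t)$. Hence $B^{\deg g}\ge q$.

\smallskip\noindent\textbf{Case 2.} $g$ is not cyclotomic and $n\ge2t$. The field $\BF_q$ is a quotient of the ring $\BZ[x]/(g,x^t-1)$. This ring is finite, of order
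\[
|\mathrm{Res}(g,x^t-1)|\le2^{\deg g}M(g)^t,
\]
and \eqref{eq:g} follows.

\smallskip\noindent\textbf{Case 3.} $g$ is not cyclotomic and $n\ge2\log q/\ell(a)$. If $\deg g>\log_2q$, then $B^{\deg g}\ge q$. If not, then $\log M(g)\ge\ell(a)$, so $M(g)^{n/2}\ge q$.
\end{proof}

Let us call $a\in\BF_q$ \emph{admissible} if $\BF_q=\BZ[a]$, $a\ne0$ and $\varphi(t)\ge\log q$. For such $a$ we have $q^{1/\varphi(t)}\le e$. Since $\varphi(t)\ge\sqrt{t/2}$, the last condition holds whenever $t\ge2(\log q)^2$.

\begin{thm}\label{thm:equiv}
The following statements are equivalent.
\begin{enumerate}
\item Lehmer's conjecture holds.
\item There is a constant $C$ such that $D(\BF_q,a)\le C\log q$ for all finite fields $\BF_q$ and all admissible $a$.
\item The same is true for the prime fields.
\item There is $\delta>0$ such that $|S_{\lceil\log p\rceil}(a)|\ge p^\delta$ for all primes $p$ and all admissible $a\in\BF_p$.
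\end{enumerate}
Moreover, with an absolute constant $C_2$ and the convention $1/0=\infty$,
\begin{equation}\label{eq:two}
\frac1{2\log M_0}\le\limsup_{p\to\infty}\ \max_{a\ \mathrm{admissible}}\frac{D(\BF_p,a)}{\log p}\le\frac{C_2}{\log M_0}.
\end{equation}
\end{thm}
\begin{proof}
We have $\ell(a)\ge\log M_0$ and $M_0<2$. So Theorem~\ref{thm:field} gives (1)$\Rightarrow$(2) and the upper bound in \eqref{eq:two}. The implication (2)$\Rightarrow$(3) is trivial.

\smallskip\noindent
(1)$\Rightarrow$(4). By Theorem~\ref{thm:field}, there are a constant $A$, independent of $p$ and $a$, and an integer $n\le A\log p$ such that every residue equals $\sum_{j<n}c_ja^j$ with $\sum c_j^2\le An$. Let $K$ be a positive integer. Write $c=c'+c''$, where $c'$ keeps the entries of modulus at most $K$ and $c''$ keeps the others. Then $\|c''\|_1\le\eta n$ with $\eta=A/K$. The number of such integer vectors is at most
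\[
\binom{2n+\lfloor\eta n\rfloor}{\lfloor\eta n\rfloor}\le\Bigl(\frac{e(2+\eta)}{\eta}\Bigr)^{\eta n}.
\]
We fix $K$, depending only on $A$, so that this is at most $p^{1/2}$. The vector $c'$ is a sum of $K$ vectors from $\{0,1\}^n$ minus a sum of $K$ others. Therefore $p\le|S_n(a)|^{2K}p^{1/2}$. Finally, put $l=\lceil\log p\rceil$ and cut the digits into blocks of length $l$. This gives $|S_n(a)|\le|S_l(a)|^{\lceil A\rceil}$, so (4) holds with $\delta=1/(4K\lceil A\rceil)$.

\smallskip\noindent
(3)$\Rightarrow$(1) and (4)$\Rightarrow$(1). This direction is essentially in \cite{BV}. Let $g$ be monic and irreducible of degree $d$, with $1<M(g)<2$. Its roots are units, and $M_0$ is the infimum of $M(g)$ over such $g$.

By the prime ideal theorem, $g$ has a root $a\in\BF_p$ for $\gg_gX/\log X$ primes $p\le X$. If such a root is not admissible, then $p$ divides $\mathrm{Res}(g,x^t-1)$ for some $t<2(\log X)^2$. This resultant is a non-zero integer of modulus at most $2^{d+t}$, so only $O_g((\log X)^4)$ primes are affected. Hence $g$ has an admissible root $a$ modulo infinitely many primes. Along these primes, Lemma~\ref{lem:count} yields
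\[
\liminf\frac{D(\BF_p,a)}{\log p}\ge\frac1{2\log M(g)},\qquad
\limsup\frac{\log|S_{\lceil\log p\rceil}(a)|}{\log p}\le\log M(g).
\]
The first inequality gives the lower bound in \eqref{eq:two}, and with it (3)$\Rightarrow$(1). The second shows that (4) implies $\log M_0\ge\delta$.
\end{proof}

The next two corollaries are unconditional.

\begin{cor}\label{cor:dob}
For all sufficiently large $q$ and all admissible $a\in\BF_q$,
\[
D(\BF_q,a)\ll\log q\,\Bigl(\frac{\log\log q}{\log\log\log q}\Bigr)^3.
\]
\end{cor}
\begin{proof}
By Dobrowolski's theorem \cite{Do}, an integer polynomial $g$ of degree at most $d$, where $d\ge3$, has either $M(g)=1$ or $\log M(g)\gg(\log\log d/\log d)^3$. Use this with $d=\lfloor\log_2q\rfloor$ to bound $\ell(a)$ in Theorem~\ref{thm:field}.
\end{proof}

\begin{cor}\label{cor:cayley}
Let $a\in\BF_q$ be admissible. Then $D(\BF_q,a)\ll t$. Moreover, the Cayley graph of the group $\BF_q\rtimes\langle a\rangle$, with the generators $x\mapsto x+1$ and $x\mapsto ax$, has diameter $\asymp t$.
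\end{cor}
\begin{proof}
Since $t\ge\log q$, Theorem~\ref{thm:field} applies with $n\ll t$ and gives the first claim. For every $b\in\BF_q$, Horner's rule turns \eqref{eq:rep} into a word of length $O(t)$ representing $x\mapsto a^{n-1}x+b$. At most $t$ further letters change $a^{n-1}$ into any prescribed power of $a$. The lower bound comes from the cyclic quotient $\langle a\rangle$.
\end{proof}

For the full affine group one may allow arbitrary generators.

\begin{cor}\label{cor:aff}
If Lehmer's conjecture holds, then for every generating set of the group $\{x\mapsto ux+v\mid u\in\BF_p^*,\ v\in\BF_p\}$, the Schreier graph on $\BF_p$ has diameter $O(\log p)$, with an absolute implied constant.
\end{cor}
\begin{proof}
Let $p\ge3$, and let $s$ be the largest prime power dividing $p-1$. Then $p-1\le\mathrm{lcm}(1,\dots,s)\le e^{O(s)}$ by Chebyshev's estimate, so $s\gg\log p$. The multipliers of the generators generate $\BF_p^*$. Hence some generator $h$ has a multiplier $a$ whose order $t$ is divisible by $s$. Then $\varphi(t)\ge s/2$, so $p^{1/\varphi(t)}$ is bounded.

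The group is not abelian, so the commutator of some two generators is a non-zero translation. After an affine change of coordinate, $h$ becomes $x\mapsto ax$ and this translation becomes $x\mapsto x+1$. The diameter is thus at most $4D(\BF_p,a)$, and Theorem~\ref{thm:field} completes the proof.
\end{proof}

\section{Examples}

\begin{example}
Let $g=x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$ be Lehmer's polynomial, for which $M(g)\approx1.17628$. The proof of Theorem~\ref{thm:equiv} gives infinitely many primes $p$ and admissible roots $a$ of $g$ with $D(\BF_p,a)>3\log p$.
\end{example}

\begin{example}
Suppose that the order $t$ of $a\in\BF_p$ is a prime with $t\asymp\log p$. Then Theorem~\ref{thm:field} gives $D(\BF_p,a)\asymp\log p$ unconditionally.

For smaller orders this is false. A vertex within distance $D$ of $0$ is a sum of at most $D$ of the elements $\pm a^j$, $0\le j<t$. So with $D=D(\BF_p,a)$ we have
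\[
p\le\binom{D+2t}{2t}\le\Bigl(e+\frac{eD}{2t}\Bigr)^{2t},
\]
and $t=o(\log p)$ forces $D/\log p\to\infty$.
\end{example}

\begin{example}
Theorem~\ref{thm:ring} also applies to composite moduli. Let $R=\BZ/2^k\BZ$ and $a\equiv5\pmod8$. The value at $a$ of the $s$th cyclotomic polynomial is odd unless $s$ is a power of $2$, and it is never divisible by $8$. So \eqref{eq:hyp} holds with $B=4$ for all $f$ with $M(f)=1$. If Lehmer's conjecture is true, then \eqref{eq:hyp} holds for all other $f$ once $n\ge2k\log2/\log M_0$. In that case $D(R,a)\asymp k$, uniformly in $a$.
\end{example}

\section{Final remarks and open problems}

\subsection{} Konyagin's method bounds the mixing time of the random walk $x\mapsto ax+\varepsilon$, and the diameter bound is a consequence. In general the two quantities have different orders. For $a=2$ and the modulus $2^k-1$ the diameter is $\asymp k$, whereas the mixing time is $\asymp k\log k$ \cite{CDG}. This is why we work with covering radii.

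\subsection{} The digits in \eqref{eq:rep} are bounded only in mean square. Does Lehmer's conjecture imply that $S_n(a)=\BF_p$ for all admissible $a$ and some $n=O(\log p)$? Our argument gives only statement (4) of Theorem~\ref{thm:equiv}.

\subsection{} Adding the same integer $\lceil C_0B\sqrt n\,\rceil$ to all digits in \eqref{eq:rep} makes them non-negative and merely translates the sum. So, under Lehmer's conjecture, for admissible $a$ every residue is a sum of $O((\log p)^{3/2})$ terms taken from $1,a,\dots,a^{n-1}$, where $n=O(\log p)$. Do $O(\log p)$ terms suffice? This would be the analogue of Theorem~\ref{thm:equiv} for the directed graph.

\subsection{} Does the conclusion of Corollary~\ref{cor:aff} imply Lehmer's conjecture? It would be enough to know, for polynomials $g$ of measure arbitrarily close to $M_0$, that $g$ vanishes at a primitive root modulo infinitely many primes. This is a form of Artin's conjecture.

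\begin{thebibliography}{99}

\bibitem{BV} E.~Breuillard and P.~P.~Varj\'u, \emph{On the Lehmer conjecture and counting in finite fields}, Discrete Anal. (2019), Paper No.~5.

\bibitem{BV2} E.~Breuillard and P.~P.~Varj\'u, \emph{Cut-off phenomenon for the $ax+b$ Markov chain over a finite field}, Probab. Theory Related Fields \textbf{184} (2022), 85--113.

\bibitem{CDG} F.~R.~K.~Chung, P.~Diaconis and R.~L.~Graham, \emph{Random walks arising in random number generation}, Ann. Probab. \textbf{15} (1987), 1148--1165.

\bibitem{Do} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{Ga} A.~M.~Garsia, \emph{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. \textbf{102} (1962), 409--432.

\bibitem{Gr} D.~R.~Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. \textbf{59} (1984), 600--634.

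\bibitem{He} H.~A.~Helfgott, \emph{Growth in groups: ideas and perspectives}, Bull. Amer. Math. Soc. \textbf{52} (2015), 357--413.

\bibitem{KL} B.~Klartag and J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem{Ko} S.~V.~Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. \textbf{198} (1992), 111--124.

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. (2) \textbf{199} (2024), 1--49.

\bibitem{Sch} W.~M.~Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. (2) \textbf{85} (1967), 430--472.

\bibitem{St} U.~Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. (Basel) \textbf{27} (1976), 604--610.

\end{thebibliography}

\end{document}
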